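\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{ht}
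\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\edim}{edim}

\begin{document}

\title{Hartshorne's conjecture for\\ arithmetically Cohen--Macaulay varieties\\ of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a smooth arithmetically Cohen--Macaulay variety of codimension $c$ in $\PP^N$ is a complete intersection as soon as $N\geq c\,4^c$. The bound involves neither the degree nor the number of equations, and it holds over every field. It comes from a local theorem: in any Noetherian ring, the locus where a perfect ideal of grade $c$ fails to be a complete intersection has codimension at most $c\,4^c$. For Gorenstein ideals of codimension four in characteristic zero we lower the bound to $70$. More generally, we show that the locus where such an ideal needs more than $n$ generators has codimension at most $(2n-1)(2n+2)$. The proofs use Schur functors of free resolutions in place of a structure theorem.
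\end{abstract}

\section*{Introduction}

Hartshorne conjectured in \cite{Hartshorne} that a smooth subvariety of codimension $c$ in $\PP^N$ is a complete intersection whenever $N>3c$. He also considered the analogous problem for isolated singularities. The conjecture is known under hypotheses that limit the equations of the variety. It holds when $N$ is large compared to the degree \cite{Hartshorne,BVdV,BEL,ESS}, when the variety is cut out by at most $N/2$ equations \cite{Faltings}, and when it is cut out by quadrics \cite{IR}.

It is natural to ask what happens if the variety is \emph{arithmetically Cohen--Macaulay} (ACM), that is, if its ideal is perfect. This hypothesis limits neither the degree nor the number of equations. In small codimension the answer comes from structure theorems. For $c=2$ the ideal is determinantal by the Hilbert--Burch theorem, and the variety is a complete intersection once $N\geq 6$ (see \cite[\S5]{Hartshorne}). For $c=3$ and $N\geq 10$, over $\mathbb C$, the ideal is Gorenstein by the Barth--Larsen theorem \cite{Larsen}. It is then pfaffian by the theorem of Buchsbaum and Eisenbud \cite{BE}, and the same conclusion follows. Huneke and Ulrich \cite{HU} extended these two results to ideals in the linkage class of a complete intersection (\emph{licci} ideals). If such an ideal is not a complete intersection, then it already fails to be one in codimension at most seven in $R/I$.

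The next case, $c=4$, reduces in the same way to Gorenstein ideals of codimension four, and here the method stops. The resolutions of these ideals carry multiplicative and spinor structures \cite{KM,Reid}, but no description of all of them is known. Chmiel, Guerrieri, Ni and Weyman \cite{CGNW} proved that those with six generators are hyperplane sections of pfaffian ideals, and they proposed models for seven and eight generators (see also \cite{CGNW2}). Their approach attaches the root system $E_n$ to ideals with $n$ generators. For $n\geq9$ this root system is infinite and non-licci ideals appear. As far as we know, for no $c\geq 4$ was it known that the smooth ACM varieties of codimension $c$ which are not complete intersections have bounded dimension.

The aim of this paper is to prove such a bound in every codimension, for any number of generators. At a point where an ideal is a complete intersection of codimension $c$, its resolution reduces to a Koszul complex, of total rank $2^c$. A Schur functor whose shape depends only on $c$ and the characteristic kills every complex of that size, and no larger one. Applied to the resolution of a perfect ideal, it gives a free complex of bounded length supported exactly where the ideal is not a complete intersection. The New Intersection Theorem then bounds the codimension of that locus.

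Each ingredient has a history. Schur complexes go back to \cite{Lascoux,ABW}. Their vanishing is governed by the hook theorem of Berele and Regev \cite{BR}, which Deligne \cite{Deligne} used to measure the size of an object in a tensor category. Exterior powers of complexes were used to bound ranks in \cite{Lebelt,KPR}, and the second tensor power is the main tool in \cite{Walker}. The new step is to apply Schur functors to the local Betti numbers of a resolution, with a choice of partitions that works in every characteristic.

The paper has five sections. In \S\ref{sec:pre} we collect the results that we quote. In \S\ref{sec:schur} we bound the codimension of the locus where the Betti numbers of a free complex jump (Theorem \ref{th:jump}). In \S\ref{sec:four} we refine the argument for self-dual resolutions of length four and prove the following (see Theorem \ref{th:four}). Here $\mu$ denotes the minimal number of generators.

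\begin{mainthm}\label{main:four}
Let $R$ be a Cohen--Macaulay local ring containing $\QQ$, let $I\subset R$ be a Gorenstein ideal of codimension four, and let $n\geq4$. Every prime $\pp$ that is minimal with the property $\mu(I_\pp)>n$ has height at most $(2n-1)(2n+2)$.
\end{mainthm}

\noindent The quadratic growth in $n$ cannot be improved. In \S\ref{sec:main} we prove our main result (see Theorem \ref{th:local}, Theorem \ref{th:global} and Corollary \ref{cor:70}).

\begin{mainthm}\label{main:ci}
Let $c\geq 2$.
\begin{enumerate}
\item Let $(R,\mm)$ be a Noetherian local ring with $\dim R>c\,4^c$, and let $I\subset R$ be a perfect ideal of grade $c$. If $I_\qq$ is a complete intersection for all primes $I\subset \qq\neq\mm$, then $I$ is a complete intersection.
\item Over any field, a locally complete intersection ACM subscheme of codimension $c$ in $\PP^N$ is a complete intersection if $N\geq c\,4^c$.
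\item A smooth complex ACM variety of codimension four in $\PP^N$ is a complete intersection if $N\geq70$.
\end{enumerate}
\end{mainthm}

\noindent Part 2 is proved in a stronger form, which allows intermediate cohomology in low and in high degrees. We do not reach Hartshorne's linear range $N>3c$, and we do not remove the cohomological hypothesis. In \S\ref{sec:conj} we discuss the bounds that one should expect.

\section{Preliminaries}\label{sec:pre}

All rings are commutative and Noetherian. We recall facts on perfect ideals, on finite free complexes and on the symmetric group.

\subsection{Perfect and Gorenstein ideals}\label{sec:pre1}

Let $(R,\mm)$ be a local ring. A proper ideal $I$ of grade $c$ is \emph{perfect} if $R/I$ has projective dimension $c$. In that case $I_\qq$ is perfect of the same grade for every prime $\qq\supset I$. It is a \emph{complete intersection} if $\mu(I)=c$. Then $I$ is generated by a regular sequence, and $R/I$ is resolved by a Koszul complex. A perfect ideal is \emph{Gorenstein} if the last module in the minimal resolution of $R/I$ has rank one. This property also localizes.

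Suppose that $2$ is a unit in $R$ and that $I$ is Gorenstein of grade four. By \cite[Theorem 1.5]{BE}, the minimal free resolution of $R/I$ can be written as
\begin{equation}\label{eq:selfdual}
0\longrightarrow R\xrightarrow{\ d_4\ }F\xrightarrow{\ d_3\ }G\xrightarrow{\ d_3^*\ }F^*\xrightarrow{\ d_4^*\ }R .
\end{equation}
Here $G$ is identified with $G^*$ by a nondegenerate symmetric bilinear form $(\cdot,\cdot)$. We have $\rank F=\mu(I)$ and $\rank G=2\mu(I)-2$.

\subsection{Finite free complexes}\label{sec:pre2}

A \emph{finite free complex} $\FF$ is a bounded complex of finitely generated free modules, indexed homologically. It has \emph{length at most $\ell$} if its nonzero terms lie in $\ell+1$ consecutive degrees. For a prime $\qq$ with residue field $\kappa(\qq)$, put
\[
\beta_j(\qq)=\dim H_j(\FF\otimes\kappa(\qq)),\qquad
\beta_+(\qq)=\sum_{j\text{ even}}\beta_j(\qq),\qquad
\beta_-(\qq)=\sum_{j\text{ odd}}\beta_j(\qq),
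\]
and $\beta(\qq)=\beta_+(\qq)+\beta_-(\qq)$. The difference $\beta_+(\qq)-\beta_-(\qq)$ equals the Euler characteristic $\chi(\FF)=\sum(-1)^j\rank F_j$.

The localization $\FF_\pp$ is the direct sum of a split exact complex and a minimal complex with ranks $\beta_j(\pp)$. Hence $\FF_\pp$ is exact if and only if $\beta(\pp)=0$, and
\begin{equation}\label{eq:semicont}
\beta_j(\qq)\leq\beta_j(\pp)\qquad\text{whenever }\qq\subset\pp .
\end{equation}

We need two classical theorems. The first is due to Peskine--Szpiro, Hochster and Roberts.

\begin{thm}[New Intersection Theorem, \cite{Roberts}]\label{th:nit}
Let $\FF$ be a finite free complex of length at most $\ell$ over a local ring $R$. If the homology of $\FF$ is nonzero and has finite length, then $\dim R\leq\ell$.
\end{thm}

\begin{thm}[Acyclicity Lemma, {\cite[Ch.~I, Lemme 1.8]{PS}}]\label{th:acyclic}
Let $0\to F_s\to\cdots\to F_0$ be a finite free complex over a local ring of depth at least $s$. If $H_j(\FF)$ has finite length for all $j\geq1$, then $H_j(\FF)=0$ for all $j\geq1$.
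\end{thm}

\subsection{Partitions and the symmetric group}\label{sec:pre3}

Let $\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$ be a partition of $D=|\lambda|$. Fill its diagram with $1,\ldots,D$, row by row. Let $P,Q\subset\mathfrak S_D$ be the subgroups preserving each row and each column respectively. The Young symmetrizer is
\[
y_\lambda=\Big(\sum_{\sigma\in P}\sigma\Big)\Big(\sum_{\tau\in Q}\sgn(\tau)\,\tau\Big)\in\ZZ[\mathfrak S_D].
\]
It satisfies $y_\lambda^2=h_\lambda y_\lambda$, where $h_\lambda$ is the product of the hook lengths of $\lambda$ \cite[Lecture 4]{FH}. Therefore $e_\lambda=y_\lambda/h_\lambda$ is an idempotent of $\ZZ[1/h_\lambda][\mathfrak S_D]$.

If $V=V_+\oplus V_-$ is a $\ZZ/2$-graded module, then $\mathfrak S_D$ acts on $V^{\otimes D}$ with the Koszul sign rule.

\begin{thm}[Hook theorem, \cite{BR}; see also {\cite[Corollaire 1.9]{Deligne}}]\label{th:hook}
Let $V=V_+\oplus V_-$ be a $\QQ$-vector space with $\dim V_+=a$ and $\dim V_-=b$. Then $e_\lambda V^{\otimes D}=0$ if and only if $\lambda_{a+1}>b$.
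\end{thm}

The \emph{Durfee size} of $\lambda$ is the largest $r$ with $\lambda_r\geq r$. If $\lambda$ has Durfee size $r$, then for every $b\geq0$
\begin{equation}\label{eq:durfee}
\lambda_{b+1}>b\quad\Longleftrightarrow\quad b<r .
\end{equation}
Put $B(\lambda)=\{\lambda_i-i : i\geq1\}\subset\ZZ$. We use two standard facts about this set (see \cite[\S I.1]{Macdonald} and \cite[\S2.7]{JK}).
\begin{itemize}
\item[(P1)] Let $A$ and $L$ be two sets of $r$ non-negative integers each. There is a unique partition with $B(\lambda)=A\cup\{x<0 : -1-x\notin L\}$, namely $(A\,|\,L)$ in Frobenius notation. It has Durfee size $r$, and $|\lambda|=r+\sum_{x\in A}x+\sum_{x\in L}x$.
\item[(P2)] The hook lengths of $\lambda$ are the differences $x-x'$ with $x\in B(\lambda)$, $x'\notin B(\lambda)$ and $x'<x$.
\end{itemize}

\section{Schur complexes and jumps of Betti numbers}\label{sec:schur}

\subsection{The support of a Schur complex}

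Let $R$ be a local ring, let $\FF$ be a finite free complex over $R$, and let $\lambda$ be a partition of $D$ whose hook lengths are units in $R$. The group $\mathfrak S_D$ acts on $\FF^{\otimes D}$ by chain maps, with the Koszul sign rule. We define
\[
S_\lambda\FF:=e_\lambda\,\FF^{\otimes D}.
\]
This is a direct summand of $\FF^{\otimes D}$. It is therefore a finite free complex, and its formation commutes with base change. If $\FF$ has length at most $\ell$, then $S_\lambda\FF$ has length at most $\ell D$.

\begin{lem}\label{lem:support}
Let $\qq$ be a prime of $R$. The complex $(S_\lambda\FF)_\qq$ is exact if and only if the Betti numbers of $\FF$ satisfy
\begin{equation}\label{eq:small}
\lambda_{\beta_+(\qq)+1}>\beta_-(\qq).
\end{equation}
\end{lem}

\begin{proof}
Write $\kappa=\kappa(\qq)$ and $H=H(\FF\otimes\kappa)$. The K\"unneth isomorphism between $H^{\otimes D}$ and $H((\FF\otimes\kappa)^{\otimes D})$ is $\mathfrak S_D$-equivariant. Taking homology commutes with taking the image of an idempotent. Hence
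\[
H(S_\lambda\FF\otimes\kappa)\cong e_\lambda H^{\otimes D},
\]
and $(S_\lambda\FF)_\qq$ is exact if and only if this space is zero.

Let $\Lambda=\ZZ[1/h_\lambda]$, and let $V$ be the free $\ZZ/2$-graded $\Lambda$-module with even part of rank $\beta_+(\qq)$ and odd part of rank $\beta_-(\qq)$. Then $e_\lambda V^{\otimes D}$ is a direct summand of $V^{\otimes D}$, so it is a free $\Lambda$-module. Its base change to $\kappa$ is $e_\lambda H^{\otimes D}$. Thus $e_\lambda H^{\otimes D}=0$ if and only if $e_\lambda(V\otimes\QQ)^{\otimes D}=0$. Now apply Theorem \ref{th:hook}.
\end{proof}

\begin{prop}\label{prop:purity}
Let $(R,\mm)$ be a local ring, let $\FF$ be a finite free complex of length at most $\ell$, and let $\lambda$ be a partition whose hook lengths are units in $R$. Assume that \eqref{eq:small} holds for every prime $\qq\neq\mm$. If $\dim R>\ell\,|\lambda|$, then \eqref{eq:small} holds for $\qq=\mm$ as well.
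\end{prop}

\begin{proof}
By Lemma \ref{lem:support}, the homology of $S_\lambda\FF$ has finite length. This complex has length at most $\ell|\lambda|<\dim R$, so it is exact by Theorem \ref{th:nit}. Apply Lemma \ref{lem:support} again.
\end{proof}

\subsection{Partitions with hook lengths prime to $p$}

In characteristic zero we could take $\lambda$ to be a square. In small characteristic the idempotent of a square is not defined, and we replace the square by a $p$-core with the same Durfee size.

\begin{lem}\label{lem:core}
Let $p$ be a prime number and let $r\geq1$. There is a partition $\lambda$ of Durfee size $r$, with no hook length divisible by $p$, such that $|\lambda|\leq r(9r-5)/4$.
\end{lem}

\begin{proof}
Put $u=\lceil p/2\rceil$ and $v=\lfloor p/2\rfloor$, so that $u+v=p$. Let $A$ consist of the $r$ smallest non-negative integers whose remainder modulo $p$ is less than $u$. Let $L$ consist of the $r$ smallest non-negative integers whose remainder is less than $v$. Let $\lambda$ be the partition given by (P1), and put $B=B(\lambda)$.

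We claim that $x\in B$ implies $x-p\in B$. There are three cases.
\begin{itemize}
\item If $x\geq p$, then $x\in A$, and so $x-p\in A$.
\item If $0\leq x<p$, then $x\leq u-1$. So $-1-(x-p)=p-1-x$ lies between $v$ and $p-1$, and it is not in $L$.
\item If $x<0$, then $-1-x$ is a non-negative integer outside $L$. Hence $(-1-x)+p$ is also outside $L$.
\end{itemize}
This proves the claim. By (P2), no hook length is divisible by $p$.

Number the elements of $A$ increasingly by $i=0,\ldots,r-1$. If $i=su+t$ with $0\leq t<u$, then the $i$-th element is $sp+t\leq ip/u$. In the same way, the $i$-th element of $L$ is at most $ip/v$. The sum $p/u+p/v=p^2/(uv)$ equals $4$ for $p=2$, and it equals $4p^2/(p^2-1)\leq 9/2$ for odd $p$. Therefore
\[
|\lambda|\leq r+\frac92\binom r2=\frac{r(9r-5)}4. \qedhere
\]
\end{proof}

\subsection{The height of a jump locus}

\begin{thm}\label{th:jump}
Let $R$ be a Noetherian ring and let $\FF$ be a finite free complex of length at most $\ell$ with $\chi(\FF)=0$. Let $a\geq0$, and let $\pp$ be a prime that is minimal with the property $\beta(\pp)>2a$. Then
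\[
\height\pp\leq \ell\left\lfloor\frac{(a+1)(9a+4)}4\right\rfloor .
\]
In particular $\height\pp\leq4\ell a^2$ if $a\geq2$. If the characteristic of $\kappa(\pp)$ is zero or greater than $2a+1$, then $\height\pp\leq\ell(a+1)^2$.
\end{thm}

\begin{proof}
We may assume that $R$ is local with maximal ideal $\pp$. Put $r=a+1$. If the residue characteristic is zero or greater than $2a+1$, let $\lambda$ be the $r\times r$ square, whose hook lengths are at most $2a+1$. Otherwise, take the partition of Lemma \ref{lem:core} for the residue characteristic. In both cases $\lambda$ has Durfee size $r$, and its hook lengths are units in $R$.

Since $\chi(\FF)=0$, we have $\beta_+(\qq)=\beta_-(\qq)=\beta(\qq)/2$ for all $\qq$. By \eqref{eq:durfee}, condition \eqref{eq:small} is then equivalent to $\beta(\qq)\leq2a$. It holds for every $\qq\neq\pp$ and fails for $\pp$. Proposition \ref{prop:purity} gives $\height\pp\leq\ell|\lambda|$.

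It remains to compare the numbers. We have $r^2\leq r(9r-5)/4=(a+1)(9a+4)/4$. The integer part of the last quantity is $16$ for $a=2$, and it is less than $4a^2$ for $a\geq3$.
\end{proof}

The ranks of the modules of $\FF$ do not appear in this bound, and this is what we need later.

\begin{example}
For $a=0$, Theorem \ref{th:jump} is the New Intersection Theorem. For $\ell=1$, in characteristic zero, it says that the locus where a square matrix has corank greater than $a$ has codimension at most $(a+1)^2$. This is the bound of Eagon and Northcott \cite{EN}. Both special cases are sharp.
\end{example}

\section{Self-dual resolutions of length four}\label{sec:four}

For a Gorenstein ideal of codimension four we can do better than Theorem \ref{th:jump}. We drop the two ends of the resolution. We then use the duality to produce a cycle in the middle degree of a Schur complex, so that only half of the length of that complex matters. The cycle is modelled on the relations among invariants of the orthosymplectic supergroup \cite{LZ}.

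Throughout this section we fix $n\geq4$. We let $(R,\mm,\kappa)$ be a local ring such that the characteristic of $\kappa$ is zero or greater than $4n$. We let $I\subset R$ be a Gorenstein ideal of grade four, with minimal resolution \eqref{eq:selfdual}.

\subsection{A cycle in the middle degree}

Consider the complex
\[
\MM:\quad 0\longrightarrow F\xrightarrow{\ d_3\ }G\xrightarrow{\ d_3^*\ }F^*\longrightarrow0,
\]
placed in degrees $1,0,-1$. Let $\{f_i\}$ and $\{f_i^*\}$ be dual bases of $F$ and $F^*$. Let $\{g_j\}$ and $\{g^j\}$ be bases of $G$ that are dual for the form $(\cdot,\cdot)$. Set
\[
\gamma=\sum_j g_j\otimes g^j-\sum_i f_i\otimes f_i^*+\sum_i f_i^*\otimes f_i\ \in(\MM\otimes\MM)_0 .
\]
We have $d_3^*g=\sum_i(g,d_3f_i)f_i^*$ for $g\in G$. So the boundaries of the three sums are, respectively,
\[
\sum_i\big(f_i^*\otimes d_3f_i+d_3f_i\otimes f_i^*\big),\qquad
\sum_i d_3f_i\otimes f_i^*,\qquad
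-\sum_i f_i^*\otimes d_3f_i .
\]
It follows that $\gamma$ is a cycle.

Let $\lambda$ be the rectangle with $2n-1$ rows of length $2n+2$, and put
\[
D=|\lambda|=(2n-1)(2n+2).
\]
The hook lengths of $\lambda$ are at most $4n$, so they are units in $R$. The complex $\TT=S_\lambda\MM$ lies in degrees $-D,\ldots,D$. Its differentials have entries in $\mm$, because those of $\MM$ do. It contains the cycle
\[
z=y_\lambda\big(\gamma^{\otimes D/2}\big)\in T_0 .
\]

\begin{lem}\label{lem:cycle}
If $\mu(I)>n$, then $z\notin\mm T_0$. In particular $z$ is not a boundary.
\end{lem}

\begin{proof}
The space $G\otimes\kappa$ has dimension $2\mu(I)-2\geq2n$ and carries a nondegenerate symmetric form. So we can choose pairwise orthogonal vectors $v_1,\ldots,v_{2n-1}$ in it with $(v_i,v_i)=t_i\neq0$. Let $\xi_i$ be the functional on $\MM\otimes\kappa$ that equals $(v_i,\cdot)$ on $G\otimes\kappa$ and vanishes on $F\otimes\kappa$ and $F^*\otimes\kappa$. Then $(\xi_i\otimes\xi_j)(\gamma)=(v_i,v_j)$. Consider the functional
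\[
\Xi=\xi_1^{\otimes(2n+2)}\otimes\cdots\otimes\xi_{2n-1}^{\otimes(2n+2)}
\]
on $\MM^{\otimes D}\otimes\kappa$. It factors through the component $G^{\otimes D}\otimes\kappa$, on which $\mathfrak S_D$ acts without signs. It is invariant under the row group $P$. Hence
\[
\Xi(z)=|P|\sum_{\tau\in Q}\sgn(\tau)\,\Xi\big(\tau\,\gamma^{\otimes D/2}\big).
\]
The rows of $\lambda$ have even length. So each factor $\gamma$ occupies two boxes in the same row, in columns $2s-1$ and $2s$ for some $1\leq s\leq n+1$. The sum over $Q$ is therefore a product over these $n+1$ pairs of columns. Each pair contributes
\[
\sum_{\tau,\tau'\in\mathfrak S_{2n-1}}\sgn(\tau)\sgn(\tau')\prod_{i=1}^{2n-1}(v_{\tau(i)},v_{\tau'(i)})=(2n-1)!\;t_1\cdots t_{2n-1}.
\]
We obtain
\[
\Xi(z)=\big((2n+2)!\big)^{2n-1}\big((2n-1)!\;t_1\cdots t_{2n-1}\big)^{n+1},
\]
which is nonzero in $\kappa$. So $z\notin\mm T_0$. All boundaries lie in $\mm T_0$, which gives the last assertion.
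\end{proof}

\subsection{The number of generators}

\begin{lem}\label{lem:exact}
Let $\qq$ be a prime with $\mu(I_\qq)\leq n$. Then $\TT_\qq$ is exact.
\end{lem}

\begin{proof}
We compute the Betti numbers of $\MM$ at $\qq$. If $I\not\subset\qq$, then \eqref{eq:selfdual} is split exact over $R_\qq$. In this case $(\beta_+,\beta_-)=(0,2)$.

If $I\subset\qq$, then $I_\qq$ is Gorenstein of grade four with $n'\leq n$ generators. The Betti numbers of $(R/I)_\qq$ are then $1,n',2n'-2,n',1$. The entries of $d_4$ lie in $I$, so $d_4$ and $d_4^*$ vanish over $\kappa(\qq)$. Hence $(\beta_+,\beta_-)=(2n'-2,2n')$.

In both cases $\beta_++1\leq2n-1$ and $\beta_-\leq2n$. Therefore $\lambda_{\beta_++1}=2n+2>\beta_-$, and Lemma \ref{lem:support} applies.
\end{proof}

\begin{thm}\label{th:four}
Let $n\geq4$. Let $R$ be a local ring whose residue characteristic is zero or greater than $4n$, and let $I\subset R$ be a Gorenstein ideal of grade four. If a prime $\pp$ is minimal with the property $\mu(I_\pp)>n$, then
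\[
\depth R_\pp\leq(2n-1)(2n+2).
\]
\end{thm}

\begin{proof}
The hypotheses pass to $R_\pp$, so we may assume that $\pp=\mm$. By Lemma \ref{lem:exact}, the homology of $\TT$ has finite length. Suppose that $\depth R\geq D+1$. We apply Theorem \ref{th:acyclic} to the complex
\[
0\longrightarrow T_D\longrightarrow\cdots\longrightarrow T_0\longrightarrow T_{-1},
\]
which has length at most $D+1$. It gives $H_0(\TT)=0$, and this contradicts Lemma \ref{lem:cycle}.
\end{proof}

For Cohen--Macaulay rings this is Theorem \ref{main:four}. Together with the main theorem of \cite{CGNW}, it shows that in large dimension the structure of an ideal can be read off from its localizations.

\begin{cor}
Let $(R,\mm)$ be a complete regular local ring containing $\QQ$ with $\dim R>154$. Let $I$ be a Gorenstein ideal of codimension four such that $\mu(I_\qq)\leq6$ for all primes $\qq\neq\mm$. Then $I$ is a complete intersection, or it is a hyperplane section of the ideal of submaximal pfaffians of a skew-symmetric $5\times5$ matrix.
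\end{cor}

\begin{proof}
Theorem \ref{th:four} with $n=6$ gives $\mu(I)\leq6$. An almost complete intersection is never Gorenstein \cite{Kunz}, so $\mu(I)\neq5$. If $\mu(I)=6$, then $I$ has the stated form by \cite[Theorem 1]{CGNW}.
\end{proof}

\subsection{Hyperplane sections of pfaffians}\label{sec:pf}

Let $n\geq4$ be even. Let $(x_{ij})$ be the generic skew-symmetric matrix of size $n+1$, and let $y$ be one more variable. Let $R$ be the polynomial ring in these variables, localized at the origin. The submaximal pfaffians of $(x_{ij})$, together with $y$, minimally generate a Gorenstein ideal $I$ of codimension four, so $\mu(I)=n+2$.

If $\qq\supset I$ is not maximal, then some $x_{ij}$ is a unit in $R_\qq$. The pfaffian ideal is then that of a matrix of size $n-1$, and $\mu(I_\qq)\leq n$. So the maximal ideal is minimal with the property $\mu(I_\pp)>n$, and its height is
\[
\binom{n+1}2+1 .
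\]
The bound of Theorem \ref{th:four} therefore has the right order of growth. For $n=4$ this example has height $11$.

\section{Perfect ideals in a large number of variables}\label{sec:main}

We can now prove Theorem \ref{main:ci}. We begin with the local statement.

\subsection{The complete intersection locus}

\begin{thm}\label{th:local}
Let $(R,\mm)$ be a Noetherian local ring and let $I\subset R$ be a perfect ideal of grade $c\geq2$. Every prime $\pp\supset I$ that is minimal with the property that $I_\pp$ is not a complete intersection has height at most $c\,4^c$.
\end{thm}

\begin{proof}
We may assume that $\pp=\mm$. Suppose that $\dim R>c\,4^c$. Let $\FF$ be the minimal free resolution of $R/I$. It has length $c$, and $\chi(\FF)=0$ because $I$ has positive grade.

Let $\qq\neq\mm$ be a prime. If $I\not\subset\qq$, then $\beta(\qq)=0$. If $I\subset\qq$, then $I_\qq$ is a complete intersection of grade $c$, and $\beta_j(\qq)=\binom cj$ for all $j$. So $\beta(\qq)\leq2^c$ in both cases. We apply Theorem \ref{th:jump} with $\ell=c$ and $a=2^{c-1}\geq2$. Since $4\ell a^2=c\,4^c<\dim R$, we get
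\[
\beta(\mm)\leq2^c .
\]

By Theorem \ref{th:nit}, the module $R/I$ does not have finite length. Choose a prime $\qq$ with $I\subset\qq\neq\mm$. By \eqref{eq:semicont} we have $\beta_j(\mm)\geq\beta_j(\qq)=\binom cj$ for all $j$. The numbers $\binom cj$ add up to $2^c$, so equality holds for every $j$. In particular $\mu(I)=\beta_1(\mm)=c$, which is a contradiction.
\end{proof}

\begin{remark}
If $R$ contains $\QQ$, the bound improves to $(c-1)\,2^{c-1}(2^{c-1}+1)$. To see this, apply Proposition \ref{prop:purity} to the minimal resolution of $I$, which has length $c-1$. At non-maximal primes its numbers $(\beta_+,\beta_-)$ are $(1,0)$ or $(2^{c-1},2^{c-1}-1)$. Take for $\lambda$ the rectangle with $2^{c-1}+1$ rows of length $2^{c-1}$. Condition \eqref{eq:small} at $\mm$ then says that the Betti numbers of $I$ add up to at most $2^c-1$, and we conclude as before. For $c=2$ the bound is $6$, which is attained by the maximal minors of a generic $2\times3$ matrix.
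\end{remark}

The next corollary is the local form of Hartshorne's problem for Cohen--Macaulay rings, with our bound in place of a linear one. It applies in particular to isolated singularities.

\begin{cor}
Let $A$ be a complete Cohen--Macaulay local ring, and put $c=\edim A-\dim A$. Assume that $A_\qq$ is a complete intersection for every non-maximal prime $\qq$. If $\edim A>c\,4^c$, then $A$ is a complete intersection.
\end{cor}

\begin{proof}
By Cohen's theorem, $A=R/I$ with $R$ regular of dimension $\edim A$. The ideal $I$ is perfect of grade $c$. If $c\leq1$, then $I$ is principal. If $c\geq2$, then $I$ is a complete intersection at all non-maximal primes containing it, and Theorem \ref{th:local} applies.
\end{proof}

\subsection{Subschemes of projective space}

For a coherent sheaf $\EE$ on $\PP^N$ we write $H^i_*(\EE)=\bigoplus_{t\in\ZZ}H^i(\EE(t))$. If $X$ is ACM of dimension $d$, then $H^i_*(\OO_X)=0$ for $0<i<d$. So part 2 of Theorem \ref{main:ci} is the case $\EE=\OO_X$, $k=0$ of the following theorem. For vector bundles on $\PP^N$ itself, splitting criteria of this kind are proved in \cite{EG,KPR}.

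\begin{thm}\label{th:global}
Let $X\subset\PP^N$ be a nonempty locally complete intersection subscheme of pure codimension $c\geq2$ over a field, and put $d=N-c$. Let $\EE$ be a vector bundle of rank $\rho\geq1$ on $X$, and let $k\geq0$. Assume that
\[
H^i_*(\EE)=0\quad\text{for }k<i<d-k,\qquad\text{and}\qquad N\geq(c+2k)\,\rho^2\,4^c .
\]
Then $X$ is a complete intersection, and $\EE$ is a direct sum of line bundles $\OO_X(t)$.
\end{thm}

\begin{proof}
Let $R$ be the homogeneous coordinate ring of $\PP^N$, let $\mm$ be its irrelevant ideal, and let $I$ be the saturated ideal of $X$. Let $\EE_U$ be the pullback of $\EE$ to $U=\Spec R\setminus\{\mm\}$. We work in the derived category of graded $R$-modules. The complex $C=\RG(U,\EE_U)$ has cohomology modules $H^i_*(\EE)$, and $\RG_\mm(C)=0$. The inequality on $N$ gives $d>2k$.

\medskip\noindent\emph{Step 1: a short free complex.}
Consider the truncation triangle
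\[
\tau_{\leq k}C\longrightarrow C\longrightarrow\tau_{>k}C .
\]
The scheme $X$ is Cohen--Macaulay of pure dimension $d$, and $\EE$ is locally free. By Serre vanishing and duality, $H^0_*(\EE)$ is finitely generated and $H^i_*(\EE)$ has finite length for $0<i<d$. So $\tau_{\leq k}C$ has bounded, finitely generated cohomology. It is represented by a minimal graded finite free complex $\FF$ with $H_{-i}(\FF)=H^i_*(\EE)$ for $0\leq i\leq k$, and with no other homology. By minimality, $F_j=0$ for $j<-k$.

The cohomology of $\tau_{>k}C$ is $\mm$-power torsion, and by hypothesis it lies in degrees at least $d-k$. Applying $\RG_\mm$ to the triangle gives $\RG_\mm(\FF)\cong(\tau_{>k}C)[-1]$. Hence $H^i_\mm(\FF)=0$ for $i\leq d-k$.

Let $s$ be the largest index with $F_s\neq0$. Since $H^i_\mm(R)=0$ for $i\neq N+1$, we have
\[
H^{N+1-s}_\mm(\FF)=\ker\big(H^{N+1}_\mm(F_s)\to H^{N+1}_\mm(F_{s-1})\big).
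\]
The complex $\FF$ is minimal, so this kernel contains the socle of $H^{N+1}_\mm(F_s)$, which is nonzero. Therefore $N+1-s>d-k$, that is, $s\leq c+k$. We conclude that $\FF$ has length at most $c+2k$.

\medskip\noindent\emph{Step 2: its Betti numbers.}
The restriction of $\FF$ to $U$ is quasi-isomorphic to $\EE_U$. Let $\qq\in U$. If $I\not\subset\qq$, then $\beta(\qq)=0$; in particular $\chi(\FF)=0$. If $I\subset\qq$, then the stalk of $\EE_U$ is $(R_\qq/I_\qq)^\rho$, and $I_\qq$ is a complete intersection of grade $c$. So $\beta_j(\qq)=\rho\binom cj$ for all $j$.

We apply Theorem \ref{th:jump} with $\ell=c+2k$ and $a=\rho\,2^{c-1}$. The height of $\mm$ is $N+1>4\ell a^2$, so $\beta(\mm)\leq\rho\,2^c$. Since $X$ is nonempty, there is a prime $\qq$ with $I\subset\qq\subsetneq\mm$. Comparing with it by \eqref{eq:semicont}, we obtain
\[
\rank F_j=\beta_j(\mm)=\rho\binom cj\qquad\text{for all }j .
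\]

\medskip\noindent\emph{Step 3: conclusion.}
In particular $F_j=0$ for $j<0$. So $\FF$ is the minimal free resolution of $H^0_*(\EE)$, and this module has $\rho$ generators. It is annihilated by $I$, so there is a surjection
\[
\varphi\colon\bigoplus_{i=1}^\rho(R/I)(t_i)\longrightarrow H^0_*(\EE).
\]
The associated map of sheaves is a surjection between vector bundles of rank $\rho$ on $X$. Hence it is an isomorphism, and $\EE\cong\bigoplus\OO_X(t_i)$. Since $I$ is saturated, $\varphi$ is injective as well. Comparing first Betti numbers gives $\rho\,\mu(I)=\rank F_1=\rho c$. Thus $I$ is generated by $c$ forms.
\end{proof}

In codimension four we use Theorem \ref{th:four} instead.

\begin{cor}\label{cor:70}
Let $X\subset\PP^N$ have codimension four, with $N\geq70$. Then $X$ is a complete intersection in each of the following cases.
\begin{enumerate}
\item $X$ is an arithmetically Gorenstein locally complete intersection, over a field of characteristic zero or at least $17$.
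\item $X$ is a smooth complex ACM variety.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case, localize the homogeneous coordinate ring of $\PP^N$ at the irrelevant ideal. We get a regular local ring of dimension at least $71$. In it, the ideal of $X$ is Gorenstein of grade four and needs at most four generators at every non-maximal prime. For $n=4$ the bound in Theorem \ref{th:four} is $70$. So the ideal has four generators.

In the second case, $2\dim X-N\geq2$. By the Barth--Larsen theorem \cite{Larsen}, the Picard group of $X$ is generated by $\OO_X(1)$. So $\omega_X\cong\OO_X(t)$ for some $t$. An ACM variety with this property is arithmetically Gorenstein, and the first case applies.
\end{proof}

\section{Conjectural bounds}\label{sec:conj}

Let $f(c)$ be the supremum of the heights of the primes $\pp$ in Theorem \ref{th:local}, taken over all perfect ideals of grade $c$ in regular local rings. Our main theorem says that $f(c)$ is finite, and that $f(c)\leq c\,4^c$. The Hilbert--Burch theorem gives $f(2)=6$. The cones over the Grassmannian $\operatorname{Gr}(2,5)\subset\PP^9$ and over the spinor variety in $\PP^{15}$ give $f(3)\geq10$ and $f(5)\geq16$.

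Hartshorne's conjecture suggests that $f(c)$ grows linearly. The proof above uses only the Betti numbers of the Koszul complex, whose sum is already exponential in $c$. A better bound will presumably have to use the multiplicative structure of the resolution. We do not know whether $f(c)$ is bounded by a polynomial.

For Gorenstein ideals of codimension four in characteristic zero, the optimal bound lies between $11$ and $70$, by \S\ref{sec:pf} and Theorem \ref{th:four}. For licci ideals it equals $11$ by \cite{HU}. The conjectural models of \cite{CGNW} with seven and eight generators are licci, so any example of larger height should have at least nine generators. We expect that there is none.

\begin{conjecture}
Let $R$ be a regular local ring of dimension at least $12$, and let $I\subset R$ be a Gorenstein ideal of codimension four. If $I$ is a complete intersection at every non-maximal prime containing it, then $I$ is a complete intersection.
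\end{conjecture}

By the proof of Corollary \ref{cor:70}, this would give Hartshorne's conjecture for complex ACM varieties of codimension four in its full range.

\end{document}
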